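\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\q}{\mathfrak q}
\newcommand{\sq}{\mathfrak{sq}}
\newcommand{\D}{\mathcal D}
\newcommand{\Sh}{\mathcal S}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RInd}{\operatorname{RInd}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\kap}{\operatorname{cap}}

\title{Blocks of the Lie Superalgebra $\q(n)$\\ and Coherent Sheaves on Iterated Blow-ups}
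\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n$, we identify the derived category of the principal block of finite-dimensional $\q(n)$-supermodules with a category of coherent sheaves on a tower of smooth varieties. The tower is obtained from the spectrum of the cohomology ring by successive blow-ups in codimension two. The trivial module corresponds to the structure sheaf, geometric induction to the exceptional divisors, and projective covers to line bundles on iterated $\mathbf P^1$-bundles. In particular, all Ext groups between simple modules are coherent cohomology groups. We compute them in every degree for $\q(3)$.
\end{abstract}

\section{Introduction}

The integral blocks of the queer Lie superalgebra $\q(n)$ lack two properties that govern the blocks of $\mathfrak{gl}(m|n)$. Already for $n=3$, the principal block is not a highest weight category, and its quiver has relations that are not quadratic \cite{GS}. The usual methods of Kazhdan--Lusztig theory therefore do not determine its homological algebra.

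The characters of the finite-dimensional simple modules were found by Penkov and Serganova \cite{PS}, and again by Brundan \cite{B}. Blocks with half-integer weights are described by Khovanov arc algebras \cite{BD}, as are the blocks of $\mathfrak{gl}(m|n)$ \cite{BSt}. For integer weights, Mazorchuk and Miemietz \cite{MM} gave the quiver and relations for $\q(2)$. Grantcharov and Serganova \cite{GS} did so for $\q(3)$. Building on \cite{Se}, they also reduced the general problem to the principal block. For general $n$, Gorelik \cite{Go} found a necessary condition for $\Ext^1$ between simple modules to be non-zero, which is sufficient for most weights.

We describe the whole derived category of the principal block, for every $n$. The spectrum of the cohomology ring of $\q(n)$ is the affine space of monic polynomials $s(t)$ of degree $n$. Blow up the locus where $t^2$ divides $s$, and continue to blow up in the manner explained in Section~\ref{sec:var}. The modules whose weights are bounded by $N$ then correspond to coherent sheaves on the $N$-th blow-up. As in Koszul duality, the weight of a $\C^*$-action contributes to the cohomological degree. The block itself is the heart of an explicit $t$-structure. The main tools are geometric induction and the categorical action constructed by Brundan and Savage \cite{BSa}. We use the latter only to produce a grading.

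The statement is in the spirit of the equivalence of Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG} for quantum groups. Our varieties are built from the spaces of lattices of Cautis and Kamnitzer \cite{CK}, and the functors $\kap_a$, $a\geq1$, of Section~\ref{sec:proj} are adapted from theirs. Sheaves on components of two-block Springer fibres were related to arc algebras in \cite{SW,AN}. The proof of Proposition~\ref{graded} follows Rouquier's argument for the uniqueness of minimal categorifications \cite{R}.

Section~\ref{sec:main} defines the varieties and states the main result, Theorem~\ref{main}. In Section~\ref{sec:ind} we use geometric induction to glue the principal block of $\q(n)$ from smaller pieces. Section~\ref{sec:gr} constructs a grading for which the cohomology ring is pure. In Section~\ref{sec:eq} we identify the gluing with that of a blow-up. Section~\ref{sec:proj} treats the projective covers and the case $n=3$.

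\section{Preliminaries and main theorem}\label{sec:main}

\subsection{General definitions}

We work over $\C$. All dg categories are taken over super vector spaces, with signs governed by the sum of degree and parity. They are closed under shifts, cones, direct summands and the parity change $\Pi$. Functors between them are derived functors, given by bimodules. Morphisms of both parities are allowed, so that
\[
\Hom^k(M,M')=\Ext^k(M,M')\oplus\Ext^k(M,\Pi M').
\]
We write $\cong$ for isomorphism up to $\Pi$, and $\approx$ for isomorphism up to $\Pi$ and a shift.

\subsection{The category $\mathcal F$}

Let $G=Q(n)$, let $V$ be its natural module, and let $\mathcal F^n$ be the category of finite-dimensional $G$-modules. Up to $\Pi$, its simple objects are the modules $L(\lambda)$, where $\lambda\in\Z^n$ is non-increasing and only the entry $0$ may repeat. Let $P(\lambda)$ be the projective cover of $L(\lambda)$. The central character of $L(\lambda)$ determines, and is determined by, $\wt(\lambda)=\sum_i\delta_{\lambda_i}$, where $\delta_{-a}=-\delta_a$. The \emph{principal block} is given by $\wt=0$. Its highest weights are
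\begin{equation}\label{princ}
\lambda=(a_1,\dots,a_k,0,\dots,0,-a_k,\dots,-a_1),\qquad a_1>\dots>a_k>0.
\end{equation}
By \cite[Theorem 5.8]{Se} and \cite[Section 5]{GS}, every block of $\mathcal F^n$ reduces to the principal block of some $\q(m)$, possibly tensored with a Clifford algebra on one generator.

Let $\D(n)$ be the bounded derived category of the principal block. Let $\D_N(n)$ be the full subcategory generated by the $L(\lambda)$ with $\lambda_1\le N$. Thus $\D(n)=\bigcup_N\D_N(n)$. We denote the inclusion $\D_{N-1}(n)\to\D_N(n)$ by $i$. For $n<0$ these categories are zero.

By \cite{BKN} and \cite[Theorem 3.1]{GS},
\[
R_n:=\Hom^\bullet(\C,\C)=\C[\mathfrak{gl}_n]^{GL_n}=\C[c_1,\dots,c_n],
\qquad \det(t+x)=t^n+c_1t^{n-1}+\dots+c_n,
\]
where $c_j$ has degree $j$ and parity $j$. This ring acts on every $\Hom^\bullet(M,M')$ by cup product, and these modules are finitely generated.

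\subsection{The varieties $Y_N(n)$}\label{sec:var}

Identify $X(n)=\operatorname{Spec}R_n$ with the space of monic polynomials $s\in\C[t]$ of degree $n$. Put $u=t^2$. Let $Y_N(n)$ be the scheme of pairs $(\Lambda_\bullet,s)$, where $s\in X(n)$ and
\[
\C[t]=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_N\ni s,\qquad
u\Lambda_{j-1}\subset\Lambda_j,\qquad \dim\Lambda_{j-1}/\Lambda_j=1 .
\]
It is empty for $n<0$. Rescaling $t$ gives an action of $\C^*$ in which $c_j$ has weight $j$. There are equivariant maps
\[
\pi\colon Y_N(n)\to Y_{N-1}(n),\qquad \iota\colon Y_N(n-2)\hookrightarrow Y_N(n),
\]
where $\pi$ forgets $\Lambda_N$ and $\iota$ multiplies $s$ by $u$.

\begin{Lemma}
The variety $Y_N(n)$ is smooth and irreducible of dimension $n$. It is the blow-up of $Y_{N-1}(n)$ along $\iota(Y_{N-1}(n-2))$.
\end{Lemma}
\begin{proof}
The polynomial $s$ defines a section $\bar s$ of the rank two bundle $\NN=\Lambda_{N-1}/u\Lambda_{N-1}$ on $Y_{N-1}(n)$. Its zero scheme is $\iota(Y_{N-1}(n-2))$, which by induction is smooth of codimension two. The scheme $Y_N(n)$ parametrizes the lines in $\NN$ that contain $\bar s$, so it is the blow-up.
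\end{proof}

Let $e\colon E_N\hookrightarrow Y_N(n)$ be the exceptional divisor $\{s\in u\Lambda_{N-1}\}$, and let $p\colon E_N\to Y_{N-1}(n-2)$ be its projection. Note that $\iota(Y_N(n-2))$ is a divisor in $E_N$.

For a smooth quasi-projective $\C^*$-variety $Y$, let $\Sh(Y)$ be the dg category generated by the bounded complexes of equivariant coherent sheaves, with morphisms
\[
\Hom^k(\mathcal M,\mathcal M')=\bigoplus_{l+j=k}\Ext^l_Y(\mathcal M,\mathcal M')_j .
\]
Here the subscript $j$ denotes the component of weight $j$, which is given parity $j$. At the level of complexes, the weight $j$ part of $\operatorname{RHom}$ is shifted by $\Pi^j[-j]$. This shift has even total parity, so it introduces no signs. In $\Sh(Y)$, twisting by a character of $\C^*$ is the same as a shift, up to $\Pi$.

Define the functor
\[
\st_N=e_*p^*[n-1-N]\colon\ \Sh(Y_{N-1}(n-2))\to\Sh(Y_N(n)).
\]
Let $\Sh^{\le0}(Y_0(n))$ be generated under extensions and $\Pi$ by the objects $\OO[k]$, $k\ge0$. For $N\geq1$, let $\Sh^{\le0}(Y_N(n))$ be generated under extensions by $\pi^*\Sh^{\le0}(Y_{N-1}(n))$ and $\st_N\Sh^{\le0}(Y_{N-1}(n-2))$.

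\subsection{Main theorem}

To a weight \eqref{princ} we attach the following arc diagram; compare \cite{B,GSh}. Mark the positions $a_1,\dots,a_k$ in $\Z_{>0}$. Starting from $a_1$, join each marked position by a \emph{cup} to the nearest unmarked, unused position on its right. The first $n-2k$ positions that remain unused are called \emph{half-arcs}. If all these positions are at most $N$, let $C_\lambda\subset Y_N(n)$ be the subvariety defined by
\[
\Lambda_b=u^{(b-a+1)/2}\Lambda_{a-1}\ \text{ for each cup }(a,b),\qquad
\Lambda_b=t^b\C[t]\ \text{ for each half-arc }b.
\]
It is a tower of $k$ $\mathbf P^1$-bundles over a point, and $s=t^n$ on it.

\begin{thm}\label{main}
For every $n$ there are equivalences of dg categories
\[
\Phi_N\colon\ \D_N(n)\xrightarrow{\ \sim\ }\Sh(Y_N(n)),\qquad N\ge0,
\]
with the following properties.
\begin{enumerate}
\item $\Phi_0(\C)=\OO$, the functor $\Phi_0$ induces the identity on $R_n$, and $\Phi_N\,i\cong\pi^*\,\Phi_{N-1}$.
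\item $\Phi_N$ takes the standard $t$-structure to the $t$-structure with aisle $\Sh^{\le0}(Y_N(n))$.
\item Every $\Phi_N(L(\lambda))$ is a complex $\mathcal L_\lambda$ of equivariant coherent sheaves. Hence, for all $k$,
\[
\Ext^k_{\q(n)}\big(L(\lambda),L(\mu)\oplus\Pi L(\mu)\big)\cong\bigoplus_{l+j=k}\Ext^l_{Y_N(n)}(\mathcal L_\lambda,\mathcal L_\mu)_j .
\]
\item If $C_\lambda\subset Y_N(n)$ is defined, then $P(\lambda)\in\D_N(n)$, and $\mathcal P_\lambda=\Phi_N(P(\lambda))$ is a shift of a line bundle on $C_\lambda$.
\end{enumerate}
\end{thm}

Thus the principal block is the union of the hearts of these $t$-structures. Its quiver with relations is that of the Ext algebra of the sheaves $\mathcal P_\lambda$, and the $\mathcal L_\lambda$ form the dual collection. The $\mathcal L_\lambda$ are obtained recursively as intermediate extensions. We write them out for $n=3$ in Section~\ref{sec:q3}, but do not give a closed formula for them in general.

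The theorem also relates consecutive ranks.

\begin{cor}
Collapse degree and parity to their sum modulo $2$. Then the derived categories of the principal blocks of $\q(2k+1)$ and of $\q(2k)\oplus\q(1)$ become Morita equivalent.
\end{cor}
\begin{proof}
After the collapse, $\Sh(Y)$ generates the $2$-periodic perfect complexes on $Y$, whatever the action of $\C^*$. Write $s\in X(2k+1)$ as $(t+c_1)A(u)+B(u)$, with $A$ monic of degree $k$ and $\deg B<k$. The $\C[u]$-linear map $t+c_1\mapsto1$, $1\mapsto t$ sends $s$ into $X(2k)$. It gives isomorphisms $Y_N(2k+1)\simeq Y_N(2k)\times X(1)$ that commute with $\pi$.
\end{proof}

\section{Geometric induction}\label{sec:ind}

\subsection{The induction product}

Let $P\subset Q(n_1+n_2)$ be the lower block triangular parabolic subgroup with Levi subgroup $Q(n_1)\times Q(n_2)$. We write $\RInd$ for derived induction from $P$ of complexes of modules over the Levi subgroup, and put
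\[
A\circ B=\RInd(A\boxtimes B).
\]
This product is associative and adds the values of $\wt$. By Serre duality, $(A\circ B)^*\cong A^*\circ B^*[n_1n_2]$; see \cite{P,PS}. The weights of a complex will mean the weights of its cohomology. Part (c) of the next lemma is a derived version of \cite[Proposition 5.1]{GS}.

\begin{Lemma}\label{prod}
\begin{enumerate}
\item[(a)] The weights of $\RInd A$ lie in the convex hulls of the $S_n$-orbits of the weights of $A$.
\item[(b)] If $A\in\D(n_1)$ and $B\in\D(n_2)$, then $\Hom^\bullet(\C,A\circ B)=\Hom^\bullet(\C,A)\otimes\Hom^\bullet(\C,B)$. The ring $R_n$ acts through the multiplication map $X(n_1)\times X(n_2)\to X(n)$.
\item[(c)] Let $N\ge1$. Let $A$ be a complex of $Q(1)\times Q(n-1)$-modules whose weights have first coordinate $N$ and all other coordinates less than $N$. Let $M$ be a complex of $G$-modules whose weights have all coordinates at most $N$. Denote by $M_{[N]}$ the sum of its weight spaces with first coordinate $N$. Then
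\[
\Hom^\bullet(M,\RInd A)=\Hom^\bullet(M_{[N]},A),\qquad (\RInd A)_{[N]}=A .
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Over $G_{\bar0}$, the complex $\RInd A$ is filtered by the cohomology of irreducible homogeneous bundles with highest weights $\mu-\gamma$. Here $\mu$ is a weight of $A$, and $\gamma$ is a sum of distinct positive roots outside the Levi subgroup. The weight $\rho_0-\gamma$ occurs in the simple $\mathfrak{gl}_n$-module of highest weight $\rho_0$. Hence the highest weights given by Bott's theorem satisfy $w(\mu-\gamma+\rho_0)-\rho_0\le w\mu$.

(b) Let $\mathfrak u$ be the nilradical of the Lie superalgebra of $P$. The centre of $GL_{n_1}$ acts trivially on $A\boxtimes B$, and non-trivially on $H^j(\mathfrak u)$ for $j>0$. So $H^\bullet(P,A\boxtimes B)$ equals the cohomology of the Levi subgroup. Now apply Frobenius reciprocity and the K\"unneth formula.

(c) The weights of $H_j(\mathfrak u,M)$ have first coordinate at most $N-j$, and $H_0(\mathfrak u,M)_{[N]}=M_{[N]}$. This gives the first formula. For the second, use the filtration from (a). If $\gamma\ne0$, the first coordinate of $\mu-\gamma$ is less than $N$ and the others are at most $N$. Bott's theorem then produces no weight with a coordinate $N$. The terms with $\gamma=0$ contribute exactly $A$.
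\end{proof}

\subsection{Gluing}

We recall the principal block of $\q(2)$ from \cite{P,MM}; see also \cite[Section 5 and Appendix A]{GS}. Let $v(a,b)$ be the simple $Q(1)\times Q(1)$-module of weight $(a,b)$. For $a\ge1$, put $S_a=L(a,-a)$. Let $S_0$ be the non-split extension of $\C$ by $\Pi\C$. For $a\ge1$, the complexes
\[
\nabla_a=\RInd v(a,-a),\qquad \Delta_a=\RInd v(-a,a)[1]
\]
are mutually dual modules. The module $\Delta_a$ has simple top $S_a$ and radical $S_{a-1}$. The projective cover $P_a$ of $S_a$ fits into exact sequences
\begin{equation}\label{Pa}
0\to\Delta_{a+1}\to P_a\to\Delta_a\to0,\qquad 0\to\nabla_a\to P_a\to\nabla_{a+1}\to0 .
\end{equation}
Complete the map $\Delta_a\to S_a\to\nabla_a$ to a triangle
\begin{equation}\label{tri1}
\Omega_{a-1}\to\Delta_a\to\nabla_a .
\end{equation}
Then $\Omega_{a-1}\in\D_{a-1}(2)$ has cohomology $S_{a-1}$ in degrees $0$ and $1$.

We use the same symbols for the functors $\Delta_N\circ-$ and $\nabla_N\circ-$ from $\D_{N-1}(n-2)$ to $\D_N(n)$. We also put
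\[
G_N=\Omega_N\circ-\colon\ \D_N(n-2)\to\D_N(n).
\]
These functors take values in the stated categories by Lemma~\ref{prod}(a).

\begin{prop}\label{sod}
Let $N\ge1$. The functors $\Delta_N$ and $\nabla_N$ are fully faithful. Their images are the left and right orthogonals of $\D_{N-1}(n)$, and each of them generates $\D_N(n)$ together with $\D_{N-1}(n)$. Let $i^*$ and $i^!$ be the left and right adjoints of $i$, and let $r$ be the left adjoint of $\nabla_N$. Then:
\begin{enumerate}
\item[(a)] $i^!\Delta_N\cong G_{N-1}$, and $r$ is right adjoint to $\Delta_N$;
\item[(b)] $r[2-n]$ is $t$-exact and sends $L(N,\lambda',-N)$ to $L(\lambda')$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M\in\D_N(n)$. No weight of $M$ has two coordinates equal to $N$, so Lemma~\ref{prod}(c) applies to $A=M_{[N]}$. The cone of $M\to\RInd A$ has no weight with a coordinate $N$, so it lies in $\D_{N-1}(n)$. Thus the right orthogonal of $\D_{N-1}(n)$ generates $\D_N(n)$ together with $\D_{N-1}(n)$. It is identified by $\RInd$ with the category of those $A$ whose second factor has $\wt=-\delta_N$ and coordinates in $[-N,N-1]$.

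The highest weight of every simple module with $\wt=-\delta_N$ has an entry $-N$. Hence the dual of Lemma~\ref{prod}(c) shows that induction on the second factor is an equivalence onto this category. Its source consists of the complexes $v(N,-N)\boxtimes M'$ with $M'\in\D_{N-1}(n-2)$. Since $v(N,-N)$ is projective with endomorphism algebra $\C$, the source is equivalent to $\D_{N-1}(n-2)$. By associativity, the composite of the two inductions is $\nabla_N$.

The statements about $\Delta_N$ follow by duality, and (a) follows from \eqref{tri1}. Each of the two inductions is inverted by passing to an extreme eigenspace, which is an exact functor. In the second step, Serre duality adds a shift by $n-2$. This gives (b).
\end{proof}

\begin{Lemma}\label{two}
\begin{enumerate}
\item[(a)] $\Hom^\bullet(\C,\Delta_{a+1})=\Hom^\bullet(\C,\Omega_a)$ is one-dimensional and lies in degree $a$.
\item[(b)] $\Omega_a$ is the cone of a morphism $y\colon S_a[-2]\to S_a$, and $\Hom^\bullet(\C,S_a)$ is free of rank one over $\C[y]$. On this module $c_1=0$ and, after rescaling $y$, we have $c_2=y$.
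\item[(c)] For $a\ge1$ there is a triangle $\Omega_a\to\nabla_a\to\Delta_a$, whose second map factors through $S_{a-1}$.
\item[(d)] For $a\ge1$ we have $\Omega_a\circ\nabla_a\approx\nabla_a\circ\Omega_{a-1}$ and $\Omega_a\circ\Delta_a\approx\Delta_a\circ\Omega_{a-1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) For $Q(2)$ we have $H^j(\mathfrak u)\cong v(j,-j)$ for $j\ge1$, and these modules are projective. So $H^\bullet(P,v(-a-1,a+1))$ is one-dimensional and lies in degree $a+1$. The equality with $\Hom^\bullet(\C,\Omega_a)$ is Proposition~\ref{sod}(a).

(b) Let $y$ be the class that connects the two cohomology modules of $\Omega_a$. By (a), the kernel and cokernel of $y$ on $\Hom^\bullet(\C,S_a)$ have total dimension one. This graded module is bounded below, so it is free of rank one. The element $c_1$ acts by zero for reasons of degree. The element $c_2$ acts by a multiple of $y$, which is non-zero by finite generation.

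(c) Apply $i^!\colon\D_{a+1}(2)\to\D_a(2)$ to \eqref{Pa}. The second sequence gives $i^!P_a=\nabla_a$, and the first then gives the triangle. Every map $\nabla_a\to\Delta_a$ kills the socle $S_a$ of $\nabla_a$.

(d) For $b\ne0$, the only possible weight of $\RInd v(b,b)$ is $(b,b)$, which is not a highest weight. So $\RInd v(b,b)=0$. By associativity, $\nabla_a\circ\Delta_a=0=\Delta_a\circ\nabla_a$. The triangles \eqref{tri1} and (c) now show that both sides of the first formula are shifts of $\nabla_a\circ\nabla_a$. Likewise, both sides of the second are shifts of $\Delta_a\circ\Delta_a$.
\end{proof}

\section{The grading}\label{sec:gr}

\subsection{Translation functors}

For $j\ge0$, consider the component of $-\otimes V$ that adds $\delta_{j+1}-\delta_j$ to $\wt$. It equals $\sF_0$ for $j=0$ and $\sF_j\oplus\Pi\sF_j$ for $j>0$, where $\sF_j$ is a generalized eigenspace of the odd Casimir operator. Let $\sE_j$ be the right adjoint of $\sF_j$. For a block with $\wt=\sum_{a>0}w_a\delta_a$, put $h_0=-2w_1$ and $h_j=w_j-w_{j+1}$ for $j>0$.

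Let $H_d$ be the quiver Hecke--Clifford superalgebra of type $B_\infty$ on $d$ strands \cite{KKT}. We take it in the form generated by idempotents, dots, crossings, and a Clifford generator on each strand of colour $0$. It is $\Z$-graded. The Clifford generators have degree $0$, and the dots and crossings of colour $0$ have degrees $2$ and $-2$. Put $\kappa_0=2$, and $\kappa_j=1$ for $j>0$.

We use the main theorem of \cite{BSa}, applied to $\mathcal F^n$, in the following form.

\begin{thm}[Brundan--Savage]\label{BS}
The algebras $H_d$ act on $\bigoplus\sF_{j_d}\cdots\sF_{j_1}$ by natural transformations, compatibly with concatenation, and the dots act nilpotently. On a given block, let $\chi\colon\sF_k\sE_j\to\sE_j\sF_k$ be the mate of the crossing.
\begin{enumerate}
\item If $j\ne k$ or $h_j=0$, then $\chi$ is an isomorphism.
\item If $j=k$ and $h_j>0$, then $\chi$ extends to an isomorphism after $\kappa_jh_j$ copies of the identity functor, up to parity, are added to its source. They are mapped by mates of elements of $H_1$.
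\item If $j=k$ and $h_j<0$, then $\chi$ extends to an isomorphism after $\kappa_j|h_j|$ such copies are added to its target.
\end{enumerate}
\end{thm}

Induction and restriction between the cyclotomic quotients $H_d^\varpi$ satisfy the same commutation isomorphisms. For quiver Hecke superalgebras this is proved in \cite{KKO}, and it transfers to $H_d$ by the Morita superequivalence of \cite{KKT}.

\begin{prop}\label{graded}
The category $\mathcal F^n$ is the category of finite-dimensional modules over a $\Z$-graded, locally unital superalgebra. The functors $\sF_j$ and $\sE_j$ lift to graded modules, with units and counits of degree zero, and $H_d$ acts with its own degrees.
\end{prop}
\begin{proof}
Fix $K>n$, and let $L=L(-K+n-1,\dots,-K)$. This module is projective. Consider only colours $j<K$. Then $\sE_jL=0$, because the relevant blocks are empty. Also $h_j=0$ on $L$, except that $h_{K-n}=1$. By Theorem~\ref{BS}, $\sF_jL=0$ for $j\ne K-n$, and $\End(\sF_{K-n}L)=\End(L)$ is a division superalgebra. The dot therefore acts on $\sF_{K-n}L$ by zero. For the fundamental weight $\varpi$ of the node $K-n$, we obtain a homomorphism
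\begin{equation}\label{SW}
H_d^\varpi\otimes\End(L)\to\End\Big(\bigoplus_{\mathbf j}\sF_{\mathbf j}L\Big),
\end{equation}
where $\mathbf j$ runs over the words of length $d$.

This map is surjective, by induction on $d$. Indeed, $\Hom(\sF_k\sF_{\mathbf k}L,\sF_{\mathbf j}L)=\Hom(\sF_{\mathbf k}L,\sE_k\sF_{\mathbf j}L)$. Move $\sE_k$ to the right by Theorem~\ref{BS}, until it kills $L$. This presents $\sE_k\sF_{\mathbf j}L$ as a quotient of a sum of modules $\sF_{\mathbf j'}L$ with $\mathbf j'$ of length $d-1$, through mates of elements of $H_d$. A map from the projective module $\sF_{\mathbf k}L$ lifts to this sum, and the induction hypothesis applies to the lift.

The dimensions of the two sides of \eqref{SW} are computed by the same recursion, from the commutation isomorphisms and $\sE_jL=0$. So \eqref{SW} is an isomorphism. Place $\End(L)$ in degree zero. This grades the category with objects $\sF_{\mathbf j}L$.

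The module $L$ for $K$ is obtained from the one for $K+1$ by applying $\sF_K\cdots\sF_{K-n+1}$. So these graded categories form an increasing chain, and on their union the functors $\sF_j$ are graded.

It remains to see that every $P(\mu)$ is a summand of some $\sF_{\mathbf j}L$. For large $K$, all weights of $L^*\otimes L(\mu)$ are non-negative. A simple submodule of it is then a summand of some $V^{\otimes d}$, up to parity \cite{Sv}. Hence $\Hom(L\otimes V^{\otimes d},L(\mu))\ne0$. Comparing the values of $\wt$ shows that only colours $j<K$ occur. Finally, the adjoint of a graded functor is graded.
\end{proof}

\subsection{Purity}

All simple modules admit gradings. We define the \emph{weight} of a homogeneous morphism or Ext class to be $-\frac12$ times its degree in this grading.

\begin{prop}\label{pure}
The ring $R_n$ is pure: its component of cohomological degree $k$ has weight $k$.
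\end{prop}
\begin{proof}
Fix $0\le m\le n$. Consider complexes $M\in\D_1(m)$, and induce them to $G$ together with the weight $(n+1,n,\dots,m+2)$ of $Q(1)^{n-m}$. By Lemma~\ref{prod}(c), this gives an exact functor $J_m$ such that
\[
\Hom^\bullet(J_mM,J_mM')=\Hom^\bullet(M,M')\otimes\End(U_m),
\]
where $U_m=J_m\C$ is simple. The part of $\Hom^\bullet(U_m,U_m)$ of even total parity is thus $R_m=R_n/(c_{m+1},\dots,c_n)$. We show by induction on $m$ that it is pure. The case $m=0$ is trivial, and $m=n$ is the proposition.

By the tensor identity, $\sE_0$ and $\sF_0,\dots,\sF_m$ commute with this induction, because they kill the $Q(1)$-modules involved. For $Q(m)$ we have $\sF_0\C=V=v(1)\circ\C$. It follows that the graded functor $\sF_m\cdots\sF_1\sF_0$ sends $U_m$ to a non-zero sum of copies of $U_{m-1}$. It commutes with the action of $R_n$. Hence the quotient map $R_m\to R_{m-1}$ preserves weights. So $R_m$ is pure in degrees less than $m$, and $c_m$ is homogeneous. We must find the weight of $c_m$.

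For $Q(m)$ we have $\sE_0\sF_0\C=V\otimes V^*=\q(m)\oplus\Pi\q(m)$. So $\sE_0\sF_0U_m$ is a sum of two copies of the indecomposable module $J_m\q(m)$. The space $\Hom(U_m,\sE_0\sF_0U_m)=\End(\sF_0U_m)$ has dimension $2\dim\End(U_m)$. It is therefore spanned by $\End(U_m)$ and its product with the Clifford generator, and lies in degree $0$. Thus the socles of both copies lie in degree $0$.

Since $h_0=0$ on this block, $\chi\colon\sF_0\sE_0U_m\to\sE_0\sF_0U_m$ is an isomorphism, of degree $-2$. The counit composed with $\chi^{-1}$ is a non-zero map $\sE_0\sF_0U_m\to U_m$ of degree $2$. Now let $\tau\in\Hom^0(\C,\sq(m))$ be the inclusion of the centre, and let $\sigma\in\Hom^1(\C,\sq(m))$ be the class of the extension $\q(m)$. We have shown that $J_m\tau$ has weight $0$ and $J_m\sigma$ has weight $1$.

We compute with relative cochains, which are the equivariant polynomial maps of $x\in\mathfrak{gl}_m$. For the module $\q(m)$ they form two copies of $R_m[x]$, indexed by its even and odd parts. The differential maps the second copy to the first by $f\mapsto2xf$. For $\sq(m)$, the second copy is replaced by its trace-free part. Hence $\Hom^\bullet(\C,\q(m))=R_m/(c_m)$, and
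\[
\Hom^\bullet(\C,\sq(m))=R_m[x]\big/\{xf:\operatorname{tr}f=0\},\qquad \tau=[1],\quad\sigma=[x],
\]
up to scalars. The first of these modules is torsion, so the long exact sequence shows that $R_m\sigma$ is free. Taking $f$ to be the trace-free part of the adjugate of $x$, we obtain
\[
m\,c_m\tau=c_{m-1}\sigma\ne0\qquad(c_0=1).
\]
Therefore $c_m$ has weight $(m-1)+1=m$.
\end{proof}

\section{The equivalence}\label{sec:eq}

\subsection{Weightings}

A \emph{weighting} of a dg category is a Morita equivalent model whose morphism complexes carry an extra grading by $\frac12\Z$, called the weight. An object or functor is \emph{homogeneous} if it is represented by a weighted module or bimodule. Compositions and adjoints of homogeneous functors are homogeneous, and so are the cones of their units and counits. For homogeneous objects, $\approx$ also allows a shift of weight.

By Proposition~\ref{sod}, each $\D_N(m)$ is obtained by finitely many gluings from categories of perfect modules over polynomial rings. It is therefore smooth \cite{KL}. So functors between these categories are perfect bimodules, with finite-dimensional morphism spaces in each degree. In a finite-dimensional graded algebra every idempotent is conjugate to a homogeneous one \cite{GG}. Hence a direct summand of a homogeneous functor is homogeneous.

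\begin{Lemma}\label{system}
Fix $n$. The categories $\D_N(m)$ with $m\le n$ and $m\equiv n\pmod 2$ have weightings for which all simple modules and all the functors $i$ and $\Delta_N$ are homogeneous, and every $R_m$ is pure.
\end{Lemma}
\begin{proof}
For $m=n$ we use Propositions~\ref{graded} and~\ref{pure}. Suppose that the categories $\D_N(m)$ are weighted, with $i$ and the simple modules homogeneous and $R_m$ pure. The left orthogonal of $\D_N(m)$ in $\D_{N+1}(m)$ is generated by homogeneous objects. Transport its weighting to $\D_N(m-2)$ by $\Delta_{N+1}$. Then $\Delta_{N+1}$, $r$ and $G_N=i^!\Delta_{N+1}$ are homogeneous. So are the simple modules, by Proposition~\ref{sod}(b).

The category $\D_{N-1}(m-2)$ now has two weightings: its own, and that of a subcategory of $\D_N(m-2)$. The restriction of $rG_N$ is a homogeneous functor from the second to the first. By Lemma~\ref{two}(c), it is the fibre of a morphism $r\nabla_N\to r\Delta_N$ that factors through $r(S_{N-1}\circ-)=0$. Hence it is isomorphic to $\mathrm{Id}\oplus\mathrm{Id}[-1]$. So $\mathrm{Id}$ is homogeneous, and therefore $i$ is homogeneous for $m-2$.

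Finally, by Lemmas~\ref{prod}(b) and~\ref{two}(a), the weighted bimodule $\Hom^\bullet(\C,G_0\C)$ is free of rank one over $R_{m-2}$. The ring $R_m$ acts on it through the surjection $\iota^*\colon R_m\to R_{m-2}$. This surjection therefore preserves weights, and $R_{m-2}$ is pure.
\end{proof}

\subsection{Homology sheaves}

The category $\Sh(Y)$ is weighted by the action of $\C^*$. A perfect bimodule between $\Sh(Y')$ and $\Sh(Y)$ is an object of $\Sh(Y'\times Y)$, called its \emph{kernel} \cite{T}. A weighted perfect bimodule with integer weights is the same as a bounded complex of equivariant coherent sheaves on $Y'\times Y$. A general weighted one is a direct sum of such a complex and a half-integer weight shift of another.

Let $K\in\Sh(Y)$. On an invariant affine open subset $U$, the object $K$ is a dg module over the graded ring $\OO(U)$. Its cohomology modules glue to a coherent sheaf $\HH(K)$. We ignore the parity and equivariant structure of this sheaf. Triangles give long exact sequences for $\HH$. By the usual spectral sequences, $\HH$ commutes with a pull-back if the higher Tor sheaves of $\HH(K)$ vanish. It commutes with a push-forward that is finite on the support.

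For a complex of equivariant sheaves, $\HH(K)$ is the direct sum of its cohomology sheaves. The grading enters the proof through the following consequence:
\begin{equation}\label{rigid}
\text{if $K$ is homogeneous and $\HH(K)$ is indecomposable, then $K$ is a shift of a sheaf.}
\end{equation}

\subsection{The gluing functor}

For $m\ge2$, consider the finite map
\[
f_N\colon\ \mathbf A^1\times Y_N(m-2)\to Y_N(m),\qquad(y,\Lambda_\bullet,s)\mapsto(\Lambda_\bullet,(u+y)s).
\]
It is birational onto its image, and its restriction to $y=0$ is $\iota$.

\begin{prop}\label{key}
For all $N\ge0$ and all $m$ as in Lemma~\ref{system}, the following hold.
\begin{enumerate}
\item[$(A_N)$] There are homogeneous equivalences $\Phi_N\colon\D_N(m)\to\Sh(Y_N(m))$ that satisfy Theorem~\ref{main}(1). For $N\ge1$ they also satisfy $\Phi_N\Delta_N\approx e_*p^*\Phi_{N-1}$.
\item[$(B_N)$] $\HH(\Phi_N(S_N\circ\C))=f_{N*}\OO$, and the endomorphism $y$ acts as the coordinate $y$.
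\item[$(C_N)$] $\Phi_NG_N\approx\iota_*\Phi_N$ as homogeneous functors.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $N$, for all $m$ at once, and omit $\Phi$ from the notation. Statements $(B_N)$ and $(C_N)$ concern only $m\geq2$.

Let $N=0$. In the weighted dg algebra $\operatorname{REnd}(\C)$, lower the degree of each element by its weight. By purity, the result has cohomology only in degree $0$, so it is formal. This proves $(A_0)$. Statement $(B_0)$ follows from Lemmas~\ref{prod}(b) and~\ref{two}(b). The homology sheaf of the kernel of $G_0$ is the bimodule $\Hom^\bullet(\C,G_0\C)$, which is the structure sheaf of the graph of $\iota$. So $(C_0)$ follows from \eqref{rigid}.

Now let $N\ge1$, and put
\[
Y=Y_N(m),\quad Y'=Y_N(m-2),\quad Z=Y_{N-1}(m-2),\quad Z'=Y_{N-1}(m-4),\quad E=E_N\subset Y .
\]
We regard $Y'$ as a divisor in $E$, and $Z'$ as a subvariety of $Z$. Then $E'=p^{-1}(Z')$ is the exceptional divisor of $Y'$.

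\emph{Proof of $(A_N)$.} By Orlov's theorem \cite{O}, the functors $\pi^*$ and $e_*p^*$ are fully faithful, and their images generate $\Sh(Y)$. Moreover,
\[
\Hom^\bullet(e_*p^*b,\pi^*a)=0,\qquad \operatorname{RHom}(\pi^*a,e_*p^*b)=\operatorname{RHom}(a,\iota_*b).
\]
By Proposition~\ref{sod}, $\D_N(m)$ has a decomposition of the same form, with $G_{N-1}$ in place of $\iota_*$. A dg category with a semiorthogonal decomposition is determined by the two pieces and the gluing bimodule \cite{KL}. So $(A_N)$ follows from $(A_{N-1})$ and $(C_{N-1})$.

For later use, note that $\nabla_N$ is the cone of the counit $ii^!\Delta_N\to\Delta_N$. The kernel of $\pi^*\iota_*$ has two cohomology sheaves. Both are line bundles on $E\subset Z\times Y$, namely $\OO_E(E)$ in degree $-1$ and $\OO_E$ in degree $0$. Hence the kernels of $\Delta_N$ and $\nabla_N$ are shifts of $\OO_E$ and $\OO_E(E)$.

\emph{Proof of $(B_N)$.} Consider the triangle
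\[
S_{N-1}\circ\C\to\Delta_N\circ\C\to S_N\circ\C .
\]
For $s'\in\Lambda_{N-1}$ we have $(u+y)s'\equiv ys'$ modulo $u\Lambda_{N-1}$. So the fibre product of $f_{N-1}$ and $\pi$ is the subscheme
\[
W=\{\,y\bar s'=0\ \text{ in }\Lambda_{N-1}/\Lambda_N\,\}\subset\mathbf A^1\times E .
\]
It is a Cartier divisor, so the fibre product is Tor-independent. Its components are $0\times E$ and $\mathbf A^1\times Y'$. By $(B_{N-1})$, the homology sheaf of the first term of the triangle is the direct image of $\OO_W$.

The first map of the triangle is adjoint to $S_{N-1}\circ\C\to\Omega_{N-1}\circ\C$. By $(B_{N-1})$ and Lemma~\ref{two}(b), the latter induces reduction modulo $y$ on homology. So the first map induces the restriction $\OO_W\to\OO_E$. This is surjective, with kernel $y\OO_W\simeq\OO_{\mathbf A^1\times Y'}$. Therefore $\HH(S_N\circ\C)=f_{N*}\OO$.

Over the open set $c_m\ne0$, the map $Y\to X(m)$ is an isomorphism. There $\HH(S_N\circ\C)$ is the localization of $\Hom^\bullet(\C,S_N\circ\C)=\C[y]\otimes R_{m-2}$. Since $f_N$ is birational onto its image, $y$ acts as the coordinate on this open set, and hence everywhere.

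\emph{Proof of $(C_N)$.} We first treat $G_Ni$. By Lemma~\ref{two}(c), there is a triangle of functors $G_Ni\to\nabla_N\to\Delta_N$. On the homology sheaves of the kernels, its second map gives a map $\phi\colon\OO_E(E)\to\OO_E$. Evaluating at $\C$ means pushing forward to $Y$, which is a closed embedding on $E$. So $\HH(G_N\C)$ is an extension of the kernel and cokernel of $\phi$. By $(B_N)$ and Lemma~\ref{two}(b), it equals $\OO_{Y'}$. Hence $\phi$ is injective, with cokernel $\OO_{Y'}$. Now \eqref{rigid} gives
\begin{equation}\label{Gi}
G_Ni\approx\iota_*\pi^* .
\end{equation}
If $m<4$, the inclusion $i$ into $\D_N(m-2)$ is an equivalence, and we are done.

Otherwise, apply $G_N$ to the triangle $ii^!\to\mathrm{Id}\to\nabla_Nr$ on $\D_N(m-2)$. It shows that $G_N$ is the cone of a homogeneous morphism $G_N\nabla_Nr[-1]\to G_Nii^!$. Since $\Delta_N$ is left adjoint to $r$, this morphism is determined by its composite with $\Delta_N$. That composite is the first map of the triangle
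\begin{equation}\label{tri2}
G_N\nabla_N[-1]\to G_N\,i\,G_{N-1}\to G_N\Delta_N .
\end{equation}

By \eqref{Gi} and $(C_{N-1})$, the middle term of \eqref{tri2} is $\iota_*\pi^*\iota_*$, up to a shift that we normalize to zero. Its kernel $K$ has two cohomology sheaves. They are line bundles on $E'\subset Z'\times Y$. On the fibres of $E'\to Z'$, the sheaf $H^{-1}(K)$ has degree $-1$ and $H^0(K)$ has degree $0$.

By Lemma~\ref{two}(d), the outer terms of \eqref{tri2} are shifts of $\nabla_NG_{N-1}$ and $\Delta_NG_{N-1}$, after forgetting weights. By \eqref{rigid}, their kernels are shifted line bundles on $E'$, of fibre degrees $-1$ and $0$ respectively. Since $K$ has total rank two on $E'$, the connecting maps of \eqref{tri2} vanish on cohomology sheaves. Comparing fibre degrees, we see that the first map is an isomorphism on $H^{-1}$. So \eqref{tri2} is the truncation triangle $H^{-1}(K)[1]\to K\to H^0(K)$.

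The same construction applied to $\iota_*$ in place of $G_N$ also gives the truncation triangle of $K$. Thus $G_N$ and $\iota_*$ are cones of isomorphic morphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)--(3)]
Part (1) is contained in $(A_N)$. Part (3) holds because the simple modules are homogeneous and indecomposable.

By Proposition~\ref{sod}, the standard $t$-structure on $\D_N(n)$ is glued from those on $\D_{N-1}(n)$ and $\D_{N-1}(n-2)$ in the sense of \cite{BBD}. So $\D_N^{\le0}(n)$ is generated under extensions by $\D^{\le0}_{N-1}(n)$ and $\Delta_N[n-2]\,\D^{\le0}_{N-1}(n-2)$. The lowest degree of $\Hom^\bullet(\C,\Delta_N\circ\C)$ is $N-1$, while that of $\Hom^\bullet(\OO,\OO_{E_N})$ is $0$. This determines the shift in $(A_N)$:
\begin{equation}\label{st}
\Phi_N\,\Delta_N[n-2]\cong\st_N\Phi_{N-1}.
\end{equation}
Part (2) follows by induction.
\end{proof}

\section{Projective covers}\label{sec:proj}

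\subsection{Cap functors}

Give $t^j\in\C[t]$ weight $j$, and put $\ell_a=\Lambda_a/u\Lambda_{a-1}$. The section $s$ of $\ell_a$ has weight $n$ and vanishes on $E_a$. The bundle $\Lambda_a/u\Lambda_a$ is an extension of $\ell_a$ by $u\Lambda_{a-1}/u\Lambda_a$, which determines its determinant by induction. In $\Sh(Y_a(n))$ we obtain
\begin{equation}\label{lines}
\OO(E_a)\cong\ell_a[n],\qquad\det(\Lambda_{a-1}/u\Lambda_{a-1})\cong\OO[1-2a].
\end{equation}

The centre of the $N$-th blow-up therefore has conormal bundle with determinant $\OO[2N-1-2n]$. Hence the functor $\co_N$ that corresponds to $\nabla_N[n-2]$ is
\[
\co_N=e_*\big(p^*(-)\otimes\OO(E_N)\big)[N-n].
\]
The category $\Sh^{\ge0}$ is built from $\pi^*$ and $\co_N$ in the same way as $\Sh^{\le0}$ is built from $\pi^*$ and $\st_N$. The duality $\mathbf D=\mathcal{RH}om(-,\OO)$ commutes with $\pi^*$, and $\mathbf D\st_N\cong\co_N\mathbf D$. So $\mathbf D$ exchanges $\Sh^{\le0}$ and $\Sh^{\ge0}$.

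For $1\le a<N$, the divisor $D_a=\{\Lambda_{a+1}=u\Lambda_{a-1}\}$ in $Y_N(n)$ is a $\mathbf P^1$-bundle $\rho\colon D_a\to Y_{N-2}(n-2)$. The map $\rho$ forgets $\Lambda_a$ and $\Lambda_{a+1}$, and divides $s$ and the later lattices by $u$. Similarly, division by $t$ identifies $D_0=\{\Lambda_1=t\C[t]\}$ with $Y_{N-1}(n-1)$. Define
\[
\kap_a(M)=\rho_*(M|_{D_a}\otimes\ell_a)[a]\quad(a\ge1),\qquad\kap_0(M)=M|_{D_0}.
\]

\begin{Lemma}\label{caps}
The functors $\kap_a$, $a\ge0$, are $t$-exact.
\end{Lemma}
\begin{proof}
By \eqref{lines}, the relative canonical bundle of $\rho$ is $\ell_a^2[2a-1]$. So all the functors $\kap_a$ commute with $\mathbf D$, and it suffices to prove right exactness.

For $N\ge a+2$, base change shows that $\kap_a$ commutes with $\pi^*$. It also gives
\begin{equation}\label{far}
\kap_a\st_N\cong\st_{N-2}\kap_a\quad(a\ge1),\qquad\kap_0\st_N\cong\st_{N-1}\kap_0 .
\end{equation}
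So we may assume that $N=a+1$.

Let $a\ge1$. Then $\pi$ maps $D_a$ isomorphically onto $E_a$, and $\ell_a$ has degree $-1$ on the fibres of $\rho$. Hence $\kap_a$ kills every pull-back from $Y_{a-1}(n)$. The restriction of $e_*p^*M$ to $E_a$ is an extension of $p^*M$ and $p^*M\otimes\OO(-E_a)[1]$, and only the second term survives. The intersection $D_a\cap E_{a+1}$ is transversal and isomorphic to $Y_a(n-2)$. Together with \eqref{lines}, these facts give
\begin{equation}\label{near}
\kap_a\pi^*\st_a\cong\mathrm{Id},\qquad\kap_a\st_{a+1}\cong\pi_*\big(-\otimes\,\OO(E_a)\big).
\end{equation}
The last functor is the left adjoint $i^*$ of $\pi^*$, which is right exact.

For $a=0$ we have $\kap_0\OO=\OO$. Also $\kap_0\st_1\OO$ is the structure sheaf of $\{c_{n-1}=0\}\subset X(n-1)$, shifted by $[n-2]$. This is an extension of $\OO[n-2]$ and $\OO$, so it lies in $\Sh^{\le0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(4)]
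Remove the cups of $\lambda$ one at a time, always choosing one with adjacent ends $a,a+1$ and applying $\kap_a$. Then remove the half-arcs by $\kap_0$. The composite is a $t$-exact functor $\kappa_\lambda$ to complexes of vector spaces, since $Y_{N'}(0)$ is a point.

Up to a shift, $\kappa_\lambda$ restricts to $C_\lambda$, tensors with a line bundle and takes cohomology. By Grothendieck duality it equals $\operatorname{RHom}(\mathcal P,-)$, where $\mathcal P$ is a shifted line bundle on $C_\lambda$. On $C_\lambda$ we have $s\notin u\Lambda_N$, so the later blow-ups are isomorphisms near $C_\lambda$. Thus $\mathcal P$ represents $\kappa_\lambda$ for all larger $N$ as well. It follows that $\Hom^k(\mathcal P,\mathcal L_\mu)=0$ for all $\mu$ and all $k\ne0$. So $\mathcal P$ corresponds to a projective module. It is indecomposable because $\HH(\mathcal P)$ is, and hence it corresponds to some $P(\nu)$.

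For a principal weight $\mu$ with positive entries $b_1>\dots>b_l$, put $\Delta(\mu)=\st_{b_1}\cdots\st_{b_l}\OO$, with the pull-backs omitted. By \eqref{st}, Proposition~\ref{sod}(b) and Lemma~\ref{prod}(a), its cohomology contains $L(\mu)$, and all its composition factors have highest weight at most $\mu$.

Suppose that exactly one of the positions $a,a+1$ is marked in $\mu$. Then \eqref{far} and \eqref{near} show that $\kap_a\Delta(\mu)=\Delta(\mu')$, where $\mu'$ is obtained by deleting both positions. In the other cases $\kap_a\Delta(\mu)=0$. Therefore $\kappa_\lambda\Delta(\lambda)=\C$, which gives $\nu\le\lambda$. Since $\kappa_\lambda\Delta(\nu)\ne0$, every cup of $\lambda$ has an end marked in $\nu$, which gives $\nu\ge\lambda$.
\end{proof}

\subsection{The principal block of $\q(3)$}\label{sec:q3}

Write $L(a)=L(a,0,-a)$ and $P_{a,b}(z)=\sum_k\dim\Hom^k(L(a),L(b))\,z^k$. By duality, $P_{a,b}=P_{b,a}$. Let $\Theta\subset Y_1(3)$ be the strict transform of the plane $c_2=0$. Let $\Sigma_a\subset Y_a(3)$ be the strict transform of the surface $c_3=c_1c_2$.

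\begin{cor}
The simple modules $L(0)$, $L(1)$ and $L(a)$, $a\ge2$, correspond to $\OO$, $\OO_\Theta[-1]$ and $\OO_{\Sigma_a}[1-a]$. For $2\le a\le b$,
\begin{gather*}
P_{0,0}=\frac1{(1-z)(1-z^2)(1-z^3)},\qquad
P_{0,1}=\frac z{(1-z)(1-z^3)},\qquad
P_{1,1}=\frac{1+z^2}{(1-z)(1-z^3)},\\
P_{0,a}=\frac{z^{a-1}}{(1-z)(1-z^2)},\qquad
P_{1,a}=0,\qquad
P_{a,b}=\frac{z^{b-a}(1+z^{2a-2})}{(1-z)(1-z^2)}.
\end{gather*}
\end{cor}
\begin{proof}
We have $\Theta=\{1\in\Lambda_1\}$, and $\Sigma_a$ is the image of $f_a$. The divisor $\Theta$ meets $E_1$ transversally along a section of $p$, on which $\ell_1$ is spanned by $1$. Likewise $\Sigma_a$ meets $E_a$ along a section on which $\ell_a$ is spanned by $t+c_1$. Hence $\kap_1\OO_\Theta=\OO[1]$ and $\kap_a\OO_{\Sigma_a}=\OO[a-1]$.

The functors $\kappa_\mu$ of the larger weights $\mu$ kill these sheaves, because $\kap_b$ kills pull-backs from $Y_{b-1}(3)$. For the smaller weights, $C_\mu$ misses the support. Indeed, $1\notin\Lambda_1$ on $C_0$. Also $t\in\Lambda_a$ at the point of $\Sigma_a$ over $s=t^3$, and this fails on $C_\mu$ for $\mu<(a,0,-a)$. By Theorem~\ref{main}(4), this identifies the simple modules.

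We have $\Theta=\operatorname{Spec}\C[c_1,c_3]$ and $\Sigma_a=\operatorname{Spec}\C[c_1,c_2]$. Put $c_3'=c_3-c_1c_2$. Near these divisors, their equations are $c_2/c_3'$ and $c_3'/c_2^a$, of weights $-1$ and $3-2a$. The map $\pi$ sends $\Sigma_b$ isomorphically onto $\Sigma_{b-1}$, and $\Theta\cap\Sigma_1=\varnothing$. The formulas now follow from Theorem~\ref{main}(3) and the two-term resolution of the structure sheaf of a divisor.
\end{proof}

The coefficients of $z$ and $z^2$ count the arrows and the relations of the quiver found in \cite{GS}. The vanishing of $\Ext^1$ between $L(1)$ and $L(2)$ proved there holds in every degree, because the two sheaves have disjoint supports.

\end{document}
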